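\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,left=1.8cm,right=1.8cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newcommand{\K}{\mathsf K}
\newcommand{\LL}{\mathsf L}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\inn}{\operatorname{in}}

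\title{A Morava $K$-theory obstruction to conic bundle structures on smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no smooth complex hypersurface of degree at least $17$, of any dimension, is birational to a conic bundle or to a quadric bundle. The obstruction is enumerative: on every smooth model dominating a smooth hypersurface of degree $d$, the counts of minimal rational curves through a general point are divisible by every odd prime $p\leq d-14$. As an application, the smallest possible fiber dimension of a Mori fiber space birational to such a hypersurface tends to infinity with $d$, uniformly in the dimension.
\end{abstract}
\maketitle

\section{Introduction}

Among Mori fiber spaces, conic bundles have the smallest fibers.\footnote{We work over $\C$ throughout.} Cavenaghi--Katzarkov--Pomerleano--Zhang \cite{CKPZ} recently used genus-zero Gromov--Witten theory, in the spirit of \cite{KKPY}, to decide which threefold conic bundles are rational. We use counts of rational curves to study a question that comes before this one: which varieties have a conic bundle structure at all?

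A \emph{quadric bundle structure} on a variety $X$ is a dominant rational map $X\dashrightarrow S$ whose generic fiber is birational to a geometrically integral quadric of positive dimension. It is a \emph{conic bundle structure} if this dimension is one. Every ruled variety has such a structure, and so does every smooth cubic hypersurface of dimension at least two. For hypersurfaces of degree at least four, the existence question is raised in \cite[Section~1]{Fiammengo}, already for very general members. We answer it for all smooth members, outside finitely many degrees:

\begin{maintheorem}\label{thm:A}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d\geq17$ and of arbitrary dimension $n$. Then $X$ has no conic bundle structure, and no quadric bundle structure of any relative dimension.
\end{maintheorem}

In particular, $X$ is neither ruled nor rational. Theorem~\ref{thm:A} follows from a divisibility statement, which we describe first.

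\subsection{The enumerative calculation}

Let $W$ be a smooth projective variety. A nonconstant morphism $f:\PP^1\to W$ is \emph{free} if $f^*T_W$ is globally generated. We call the numerical class $\beta$ of a free curve \emph{minimal} if, for some ample divisor $H$, we have $H\cdot\beta<H\cdot\beta'$ for every other class $\beta'$ of a free curve. Let $T\subset W$ be a smooth closed subvariety of codimension $-K_W\cdot\beta-1$. For a general point $x\in W$, put
\[
\nu(\beta,T):=\#\{f:\PP^1\to W\text{ of class }\beta:\ f(\infty)=x,\ f(0)\in T\}/\Gm .
\]
By freeness and generic smoothness, these maps form a finite reduced scheme.

\begin{maintheorem}\label{thm:B}
Let $X$ be a smooth hypersurface of degree $d$, and let $W\to X$ be a birational morphism from a smooth projective variety. For every minimal class $\beta$ on $W$ and every $T$ as above, $\nu(\beta,T)$ is divisible by every odd prime $p\leq d-14$.
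\end{maintheorem}

When $W=X$ is covered by lines and $T$ is a linear section, the count is the classical number $d!$. The factor $p$ comes from the $p$-th Taylor coefficient, at $x$, of the equation of $X$ restricted to a line. The content of the theorem is that this factor survives all blowups.

The proof has two steps. In the first, we prove a vanishing theorem for classes on spaces of quasimaps that are defined by local conditions along the curve. We move $X$ to the Fermat hypersurface and then let its coefficients vary along the curve in a convex set. This allows us to force a Taylor coefficient of order $p^k$ to be nonzero. We work in Morava $K$-theory because there the Euler class of this coefficient vanishes, while the class of a point of a weighted projective stack does not.

In the second step, we describe curves on $W$ by local contact conditions on curves in $X$. A wall-crossing argument reduces their count to the vanishing theorem. Neither weak factorization nor a blowup formula is used.

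\subsection{Birational consequences}

A conic bundle structure produces a count equal to two, so Theorem~\ref{thm:A} follows from the case $p=3$. Combining all the available primes with Birkar's boundedness theorem, we obtain:

\begin{maincorollary}\label{cor:C}
For every $k$ there is an integer $d(k)$ with the following property. No smooth hypersurface of degree at least $d(k)$, of any dimension, admits a dominant rational map whose general fiber is uniruled of dimension at most $k$.
\end{maincorollary}

Conic bundle structures on Fano hypersurfaces have been excluded by two methods. Birational rigidity treats smooth quartic threefolds \cite{IM}, all smooth hypersurfaces with $d=n+1\geq4$ \cite{deFernex}, and general hypersurfaces with $d=n$ large \cite{Pukhlikov}. Reduction to positive characteristic treats very general hypersurfaces with $d\geq3\lceil(n+3)/4\rceil$ \cite{Kollar95}, a bound which Fiammengo lowered to $3\lceil(n+2)/4\rceil$ \cite{Fiammengo}. In these results the degree grows linearly with the dimension. Bounds independent of the dimension were obtained for stable irrationality of very general hypersurfaces by Hotchkiss \cite{Hotchkiss} and by B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ}. Stable irrationality, however, does not exclude a conic bundle structure.

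Several of our tools have earlier sources. Minimal curves through a general point underlie the theorem of Koll\'ar and Ruan on Gromov--Witten invariants of uniruled varieties, and the birational invariance theorem of Hu--Li--Ruan \cite{HLR}. Theorem~\ref{thm:B} is a statement of this kind modulo $p$. The use of Morava $K$-theory to handle orbifold moduli spaces of curves is due to Abouzaid--Blumberg \cite{ABl} and Abouzaid--McLean--Smith \cite{AMS}. Our wall-crossing is modeled on those of \cite{Givental,CFK,Zhou}.

The constant $14$ comes from two rough estimates, Lemmas~\ref{lem:phases} and~\ref{lem:residues}, and we do not expect it to be optimal. We prove nothing for $4\leq d\leq16$, and nothing about stable rationality.

\subsection{Organization of the paper}
Section~\ref{sec:basics} contains the facts on Morava $K$-theory and quasimaps that we need. The vanishing theorem is proved in Section~\ref{sec:vanishing}, and Theorem~\ref{thm:B} in Section~\ref{sec:birational}. Theorem~\ref{thm:A} and Corollary~\ref{cor:C} are deduced in Section~\ref{sec:fibrations}.

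\section{Basics of Morava $K$-theory and quasimaps}\label{sec:basics}

Fix an odd prime $p$. Let $\K$ be Morava $K$-theory at $p$, of a height $h$ to be chosen large. It is a graded-commutative complex-oriented theory with coefficients $\K^*=\mathbb F_p[v_h^{\pm1}]$. Euler classes of line bundles satisfy $\eu(\LL^w)=[w](\eu(\LL))$, where
\[
[p](z)=v_hz^{p^h},
\]
and $[w](z)$ is a unit multiple of $z$ if $p\nmid w$. In particular, $[w](z)\neq0$ in $\K^*[[z]]$ for every $w\neq0$.

\subsection{Quotient stacks}
Our smooth stacks are quotients of smooth quasi-projective varieties by products of general linear groups. Their cohomology is that of the Borel construction. For a closed subset $Y\subset\cX$ we write $\K_Y^*(\cX):=\K^*(\cX,\cX\setminus Y)$.

\begin{lemma}\label{lem:morava}
Let $\cQ$ be such a quotient, and assume that it is connected, proper, and Deligne--Mumford.
\begin{enumerate}
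\item[(i)] The Euler class of a vector bundle on $\cQ\times B\Gm$ whose weights are all nonzero is not a zero divisor.
\item[(ii)] Assume $p^h>\dim\cQ$. Let $\LL$ be a line bundle on an open subset of $\cQ$ for the classical topology. If every stabilizer acts on $\LL$ through a group of order not divisible by $p^k$, then $\eu(\LL^{p^k})=0$.
\item[(iii)] If $\cQ$ is a weighted projective stack with weights $w_1=1,w_2,\ldots,w_s$, then all points with trivial stabilizer have the same class in $\K^*(\cQ)$, and this class is nonzero.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The Morava $K$-theory of a finite group is finite-dimensional over $\K^*$ \cite{Ravenel}. By induction on equivariant cells, so is $\K^*(\cQ)$. Hence the kernel $\mathfrak n$ of restriction to a point is nilpotent. The Euler class lies in $\K^*(\cQ)[[z]]$ and reduces modulo $\mathfrak n$ to a product of nonzero series $[w](z)$. It therefore acts injectively on each $(\mathfrak n^i/\mathfrak n^{i+1})[[z]]$.

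(ii) For some $u$ prime to $p$, the bundle $\LL^{up^{k-1}}$ descends to the coarse space. For dimension reasons it is pulled back from $\C\PP^{p^h-1}$, so its Euler class $z$ satisfies $z^{p^h}=0$. Thus $\eu(\LL^{up^k})=[p](z)=0$, and this is a unit multiple of $\eu(\LL^{p^k})$.

(iii) The Gysin sequence gives $\K^*(\cQ)=\K^*[[z]]/(\prod_i[w_i](z))$. The first coordinate point has class $\prod_{i>1}[w_i](z)$, which has smaller order than the relation. The points with trivial stabilizer form a connected set.
\end{proof}

For a closed subvariety $Y$ of a smooth quasi-projective variety $V$, there is a realization map $\Omega_*(Y)\to\K^*_Y(V)$ from algebraic cobordism. It is compatible with refined pullback along morphisms of smooth varieties \cite{LM,Levine}. We call the elements of the $\K^*$-span of its image \emph{algebraic}. A class in $\K^*_Y(\cX)$ is \emph{algebraic} if its pullback to every smooth quasi-projective variety is algebraic. It suffices to test this on the usual finite-dimensional approximations of the Borel construction, since any test morphism lifts to one of them after passing to an affine bundle.

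The class of an equivariant projective resolution of $Y$ is algebraic. Algebraic classes are preserved by pullback and by enlarging the support. By the projective bundle formula, the coefficients of an algebraic class in $\K^*_{Y\times B\Gm}(\cX\times B\Gm)=\K^*_Y(\cX)[[z]]$ are algebraic.

\begin{lemma}\label{lem:extension}
If $\cX^\circ\subset\cX$ is an open substack, every algebraic class in $\K^*_{Y\cap\cX^\circ}(\cX^\circ)$ extends to an algebraic class in $\K^*_Y(\cX)$.
\end{lemma}
\begin{proof}
On each approximation this holds because restriction to an open subset is surjective on $\Omega_*$ \cite[Theorem~3.2.7]{LM}. The $\K$-cohomology of an approximation is finite in each degree. Hence the extensions can be chosen compatibly, and there are no $\lim^1$ terms.
\end{proof}

\subsection{Chains of quasimaps}
Put $\PP:=\PP^{N-1}$, and fix $x\in\PP$. A \emph{type} is a pair $\lambda=(e,l)$ of nonnegative integers, and $|\lambda|:=e+l$. For $\lambda\neq0$, let $\fQ_\lambda$ be the stack of tuples $\xi=(C,\infty,y,L,f,D)$ as follows.
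\begin{itemize}
\item $C$ is a chain of projective lines, with distinct smooth points $\infty$ on the first component and $y$ on the last.
\item $L$ is a line bundle of degree $e$. The vector $f=(f_0,\ldots,f_{N-1})\in H^0(L)^N$ is nonzero at the nodes and at $\infty$, and $[f(\infty)]=x$.
\item $D$ is an effective divisor of degree $l$ avoiding the nodes and $\infty$.
\item $L(D)$ has positive degree on every component.
\end{itemize}
This stack is smooth because $H^1(L(-\infty))=0$. Choosing a basis of $H^0(L(D))$ presents it as a quotient stack.

The nodes and the two markings are the \emph{endpoints}. We order the chain from $\infty$ to $y$. On each component we use a coordinate $t$ equal to $\infty$ at the initial endpoint and to $0$ at the final one. Removing the divisor of common zeros, or \emph{base divisor}, of $f$ gives the \emph{residual map} $f':C\to\PP$, with line bundle $L'\subset L$. The \emph{cluster} of $\xi$ is the type
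\[
\mu(\xi):=(\operatorname{ord}_yf,\ \operatorname{mult}_yD).
\]

We use two open substacks, both connected of dimension $Ne+l-1$:
\[
\cQ_\lambda:=\{\mu(\xi)=0\},\qquad
\cP_\lambda:=\{C\text{ irreducible},\ \mu(\xi)\neq\lambda\}.
\]
The first is a fiber of an evaluation map on the space of two-pointed stable quasimaps to $[\C^N\times\C/\Gm^2]$. It is therefore a proper Deligne--Mumford stack \cite{CKM}. On the second, write $f=t^ex+\cdots$ and describe $D$ by a monic polynomial. The lower coefficients identify $\cP_\lambda$ with a weighted projective stack. Its weights are $1,\ldots,e$, each repeated $N$ times, together with $1,\ldots,l$.

\subsection{Wall-crossing}
For a type $\mu=(j,\kappa)\leq\lambda$ with $\mu\neq0,\lambda$, define the \emph{wall}
\[
\iota_\mu:\cQ_{\lambda-\mu}\times B\Gm\longrightarrow\fQ_\lambda
\]
by attaching at $y$ a new last component, on which the quasimap is $t^jf(y)$ and the divisor is $\kappa\cdot0$. The group $\Gm$ rotates this component.

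\begin{lemma}\label{lem:walls}
Let $\alpha\in\K^*(\fQ_\lambda)$ satisfy $\iota_\mu^*\alpha=0$ for every wall. Then $\alpha$ vanishes on $\cQ_\lambda$ if and only if it vanishes on $\cP_\lambda$.
\end{lemma}
\begin{proof}
Let $s(\xi)$ be the degree of $L(D)$ on the last component. Consider the open substacks
\[
\cQ^w:=\{|\mu(\xi)|\leq w<s(\xi)\},\qquad
\fQ^w:=\{|\mu(\xi)|\leq w\leq s(\xi)\}.
\]
Then $\cQ^0=\cQ_\lambda$ and $\cQ^{|\lambda|-1}=\cP_\lambda$. For $0<w<|\lambda|$, the complements of $\cQ^{w-1}$ and $\cQ^w$ in $\fQ^w$ are $S^+=\{|\mu(\xi)|=w\}$ and $S^-=\{s(\xi)=w\}$, respectively.

Both are vector bundles over the disjoint union of the walls with $|\mu|=w$. For $S^+$, the fiber is the smoothing parameter of the last node. For $S^-$, it consists of the lower coefficients of $f$ and $D$ on the last component. Along a wall, each of these bundles is the normal bundle of the other stratum, and all their weights are nonzero.

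We now use the argument of Atiyah--Bott \cite{AB}. If $\alpha$ vanishes on $\fQ^w\setminus S^\pm$, then $\alpha|_{\fQ^w}$ is the pushforward of a class $\alpha'$ on $S^\pm$. Its restriction to a wall is $\alpha'$ times the Euler class of the normal bundle. Lemma~\ref{lem:morava}(i) gives $\alpha'=0$. Hence $\alpha$ vanishes on $\cQ^{w-1}$ if and only if it vanishes on $\cQ^w$.
\end{proof}

\section{Vanishing of locally defined classes}\label{sec:vanishing}

In this section and the next, $X=\{F=0\}\subset\PP$ is a smooth hypersurface of degree $d$ containing $x$, and
\begin{equation}\label{eq:range}
p+14\leq d<N.
\end{equation}
Fix $M\geq1$, and put $D^+:=D+My$. Let $\cX_\lambda\to\fQ_\lambda$ be the stack of triples $(\xi,A,g)$ with
\[
A\in\mathrm{GL}_N(\cO_{D^+}),\qquad g\in H^0(C,L^d(-\infty)),\qquad
g|_{D^+}=F(Af).
\]
It is smooth over $\fQ_\lambda$. Indeed, since $X$ is smooth, the first-order variations of $F(Af)$ with $A$ give all sections of $L^d|_{D^+}$ coming from $L'^d$. The variations of $g$ surject onto the quotient because $H^1(L'^d(-\infty))=0$.

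There is a section $\sigma(\xi):=(\xi,1,F(f))$. Let $\cX^\circ_\lambda$ be the part of $\cX_\lambda$ over $\cQ_\lambda$, and define on it $\ev:=[A(y)f(y)]\in\PP$. A condition on jets of curves in $X$ along $D^+$ defines a subset of $\{g=0\}$. The goal of this section is the following statement about classes supported there.

\begin{theorem}\label{thm:vanishing}
Assume $p^h>\dim\cQ_\lambda$. Let $Z\subset X$ be a closed subset not containing $x$. If $\alpha$ is a class on $\cX^\circ_\lambda$ with support in $\{g=0,\ \ev\in Z\}$, then
\[
\sigma^*\alpha=0\quad\text{in }\K^*(\cQ_\lambda).
\]
\end{theorem}

We drop $\lambda$ from the notation until the end of the section.

\subsection{Reduction to the Fermat hypersurface}
Choose coordinates $x_0,\ldots,x_{N-1}$ in which $x$ lies on the Fermat hypersurface and has no zero coordinate. Choose a smooth path $F_s$, $s\in\R$, of nonsingular forms vanishing at $x$, equal to $F$ for $s\leq0$ and to $\sum x_i^d$ for $s\geq1$. Write $X_s$ for the hypersurfaces. Let $O$ be an open ball centered at $x$ in the chart $x_0\neq0$, so small that it misses $Z$ and that $\partial O$ is transverse to every $X_s$.

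The stacks $\cX^\circ_s$ defined by the $F_s$ are the fibers of a submersion $\cX^\circ_\R\to\R$. Put $Y_s:=\{g=0,\ \ev\notin O\}\subset\cX_s^\circ$, and let $Y_\R$ be their union.

\begin{lemma}\label{lem:transport}
For every $s$, restriction is an isomorphism $\K^*_{Y_\R}(\cX^\circ_\R)\to\K^*_{Y_s}(\cX^\circ_s)$.
\end{lemma}
\begin{proof}
Present $\cQ$ as a quotient of a variety $\widetilde Q$, and pull everything back to $\widetilde Q$. It suffices to show that the inclusion of pairs is an isomorphism on integral homology, for then the same holds on Borel constructions.

Fix $\xi\in\widetilde Q$. The fiber of $Y_s$ over $\xi$ is a product over the points of $D^+$. Consider a point of multiplicity $r$ at which $f$ vanishes to order $j$. The corresponding factor consists of the $A$ for which $F_s(Af')$ vanishes to order $r-dj$. If $r\leq dj$, it does not depend on $s$. Otherwise, as $s$ varies, these factors form a fiber bundle over $\bigsqcup_sX_s$, or over $\bigsqcup_s(X_s\setminus O)$ if the point is $y$. By Ehresmann's theorem, the restriction of $\pi:Y_\R\to\widetilde Q\times\R$ to $\{\xi\}\times\R$ is a trivial family.

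By base change and \cite[Proposition~2.7.8]{KS}, the complex $R\pi_!\mathbb Z$ is pulled back from $\widetilde Q$. Thus the groups $H^*_c(Y_s,\mathbb Z)$ form constant sheaves on $\R$. Poincar\'e duality on the fibers of the submersion identifies these with the sheaves formed by the groups $H_*(\cX_s^\circ,\cX_s^\circ\setminus Y_s)$. The Leray spectral sequence with compact supports over $\R$ now gives the claim.
\end{proof}

The section $\sigma$ is defined for every $s$, so the lemma transports $\alpha$ to $s=1$ without changing $\sigma^*\alpha$. From now on,
\[
F=\sum_ix_i^d,\qquad \alpha\in\K^*_Y(\cX^\circ),\qquad Y=\{g=0,\ \ev\notin O\}.
\]

\subsection{A convex family of equations}
Suppose we are given continuous functions $\theta_i(\xi,t)\in[-\pi/4,\pi/4]$, $0\leq i<N$, defined for $\xi\in\cQ$ and for $t\in C$ not an endpoint. Let $\cV$ be the space of triples $(\xi,c,g)$, with $c\in\cO_{D^+}^N$ and $g\in H^0(L^d(-\infty))$, such that
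\[
g|_{D^+}=\sum_ic_if_i^d,\qquad c_i(y)=1,\qquad
\operatorname{Re}\bigl(e^{\sqrt{-1}\theta_i(\xi,t)}c_i(t)\bigr)>0\quad(t\in D).
\]
Taking $A=\operatorname{diag}(c_i^{1/d})$, with the principal branch, gives a map $\cV\to\cX^\circ$ under which $\ev=[f(y)]$. The fibers of $\cV\to\cQ$ are convex and contain $\sigma$. Where $f'$ is nonconstant we have $H^1(L'^d(-\infty-y))=0$, so the linear equations have constant rank. Over this locus, $\cV$ is an open subset of an affine bundle.

Call $t$ \emph{aligned} if the nonzero numbers among $e^{-\sqrt{-1}\theta_i(\xi,t)}f_i'(t)^d$ all have the same argument. Let
\[
I_\xi\subset H^0(L'^d(-\infty-y))\subset H^0(L^d(-\infty))
\]
be the space of sections of $L'^d(-\infty-y)$ that vanish at the aligned points of $D$.

\begin{lemma}\label{lem:tests}
For every $g'\in I_\xi$ there is a $c$ with $(\xi,c,F(f)+g')\in\cV$.
\end{lemma}
\begin{proof}
We solve $\sum c_if_i'^d=F(f')+g'$ at each point of $D^+$. At $y$ and at aligned points, take the values $c_i(t)=1$. At any other point, the nonzero terms $c_i(t)f'_i(t)^d$ range over open half-planes, at least two of which are distinct. Their sum is $\C$, so the values can again be chosen. The higher Taylor coefficients of $c$ are unconstrained, and some $f'_i(t)$ is nonzero. We can therefore solve to all orders.
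\end{proof}

We now choose the functions $\theta_i$ so that $I_\xi$ is large.

\begin{lemma}\label{lem:phases}
The $\theta_i$ can be chosen so that the following holds for all $\xi$. A component on which $f'$ has degree $m\geq1$, and on which no $f_i$ vanishes identically, has at most $4m$ aligned points.
\end{lemma}
\begin{proof}
Let $\mathcal M$ be the set of morphisms $\varphi:\PP^1\to\PP$ of degree at most $e$. Topologize it as a quotient of the projective space of $N$-tuples of polynomials of degree at most $e$. Consider the functions
\[
\varphi\longmapsto\int_{\PP^1}\frac{\varphi_i\overline{\varphi_j}}{|\varphi|^2}\,\eta,
\qquad\eta\text{ a smooth two-form}.
\]
They are continuous by dominated convergence, they separate points, and they are smooth on the manifold of maps of each fixed degree. By the Stone--Weierstrass theorem, continuous functions that are smooth on each of these manifolds are uniformly dense. They can also take prescribed values at finitely many points.

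For a continuous map $\Theta:\mathcal M\to[-\pi/4,\pi/4]^N$, put
\[
\theta(\xi,t_0):=\Theta\bigl(t\mapsto f'(t_0t)\bigr),
\]
where $f'$ is restricted to the component containing $t_0$. This is continuous, because contracting all other components to base points defines a morphism to the projective space above.

Write a nonconstant map as $\varphi(t^s)$ with $s$ maximal, and let $m=\deg\varphi$. Its aligned set is invariant under the $s$-th roots of unity. It suffices to exclude $q:=4m+1$ aligned points $t_1,\ldots,t_q$ in distinct orbits, and we may rescale so that $t_1=1$. For fixed $s$ and $m$, the tuples $(\varphi,t_2,\ldots,t_q)$ with no $\varphi_i$ identically zero form a manifold of real dimension
\[
2N(m+1)-4+2q.
\]
The $q$ points of $\mathcal M$ at which $\Theta$ is evaluated are distinct.

Fix a compact subset of this manifold. The maps $\Theta$ for which it contains no aligned tuple form an open set, and we claim that this set is dense. Approximate a given $\Theta$ by a map with values in the open cube that is smooth on each manifold of maps. Include it in a finite-dimensional family of such maps whose values at the $q$ points vary independently, near every tuple in the compact set.

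Stratify the tuples by the sets $S_k=\{i:\varphi_i(t_k^s)=0\}$. A nonzero $\varphi_i$ has at most $m$ zeros, so these conditions are independent and have real codimension $2\sum|S_k|$. Alignment imposes $\sum(N-|S_k|-1)$ further independent conditions on the parameters of the family. The total is at least $q(N-1)$. This exceeds the dimension of the manifold, because
\[
(4m+1)(N-3)>2N(m+1)-4\qquad(N\geq12).
\]
Sard's theorem proves the claim. Baire's theorem, applied to countably many compact sets, gives the required $\Theta$.
\end{proof}

\subsection{A residue estimate}
The next lemma will show that certain contour integrals do not vanish on $I_\xi$.

\begin{lemma}\label{lem:residues}
Let $P,Q,b\in\C[t]$. Assume that $\deg P=m\geq1$, that $Q$ is squarefree of degree $q\leq4m$, and that $1\leq\deg b\leq pm$. For each root $\tau$ of $P$, of multiplicity $m_\tau$, let $\omega_\tau$ be a linear combination of $1$ and $b$. Suppose that
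\[
\sum_\tau\operatorname{Res}_\tau\frac{\omega_\tau QV}{P^d}\,dt=0
\qquad\text{whenever }\deg V\leq dm-q-2.
\]
Then there is a constant $c$ such that $\omega_\tau-c$ vanishes to order at least $dm_\tau-1$ at $\tau$, for every $\tau$.
\end{lemma}
\begin{proof}
Let $R$ be the polynomial of degree less than $dm$ with $R\equiv\omega_\tau Q$ modulo $(t-\tau)^{dm_\tau}$ for all $\tau$. The displayed sum is the coefficient of $t^{-1}$ in the expansion of $RV/P^d$ at infinity. If $\deg R>q$, it is nonzero for $V=t^{dm-1-\deg R}$. Hence $\deg R\leq q$.

The Wronskian of $Q,bQ,R$ vanishes to order at least $dm_\tau-2$ at $\tau$, so it has at least $(d-2)m$ zeros. Its degree is less than
\[
3q+\deg b\leq(12+p)m\leq(d-2)m.
\]
Thus it is zero, and $R$ is a linear combination of $Q$ and $bQ$. Comparing degrees gives $R=cQ$. The conclusion follows because $Q$ has only simple roots.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vanishing}}
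Choose open balls $B\Subset B^+\Subset O$ centered at $x$. Take them so small that no coordinate vanishes on $\overline{B^+}$ and that $|\sum x_i^d|<\frac12\sum|x_i|^d$ there. Since $|\theta_i|\leq\pi/4$, no point mapped into $B^+$ is aligned. Put
\[
\cQ':=\{\xi:[f(y)]\notin B^+\}.
\]
This set is compact. By excision, it suffices to show that $\sigma^*\alpha$ vanishes in $\K^*(\cQ',\{\ev\in O\})$. We shall construct a space $\mathcal S\to\cQ'$ which induces an injection on this group, and over which $\cV$ has a section with $g\neq0$.

\medskip
\emph{Step 1: the exit component.}
Let $U\subset\cQ$ be the open set of chains having a component $C_\xi$ with the following property: its initial endpoint and all earlier ones map into $B$, while its final endpoint and all later ones map outside $\overline B$. This component is unique, and $f'$ is nonconstant on it. When nodes are smoothed, $C_\xi$ becomes part of the corresponding component of the nearby chain. Hence the multiples of the coordinate $t$ on $C_\xi$ form a line bundle $\LL$ on $U$. We regard the elements of $\LL^r_\xi$ as multiples of $t^r$.

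\medskip
\emph{Step 2: contours.}
For each $\xi\in\cQ'$ we choose a circle $\gamma=\{|t|=\mathrm{const}\}$ on one component, avoiding the base points and mapping into $B^+$. We extend it to a continuous family of such circles over a small neighborhood of $\xi$, invariantly under the stabilizer. There are two kinds of neighborhood.

If $\xi\notin U$, some node maps into $\overline B$ and is preceded by a component on which $f'$ is nonconstant. Let $\gamma$ be a small circle just after this node. On a small enough neighborhood,
\begin{equation}\label{eq:first}
\text{some point preceding $\gamma$ maps outside $\overline{B^+}$.}
\end{equation}

If $\xi\in U$, let $m$ be the degree of $f'$ on $C_\xi$, and let $p^{k-1}$ be the largest power of $p$ dividing $m$. Let $\gamma\subset C_\xi$ be close to the initial endpoint, so that the disc following $\gamma$ contains all $m$ zeros of $f_0'$ on $C_\xi$. A general hyperplane near $\{x_0=0\}$ has $m$ transverse preimages in this disc, away from base points and endpoints, and these persist under deformation. By the argument principle, on a small neighborhood contained in $U$,
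\begin{equation}\label{eq:second}
\text{the disc following $\gamma$ contains at least $p^{k-1}$ zeros of $f_0'$,}
\end{equation}
counted with multiplicity. The stabilizer of $\xi$ acts on $\LL$ by rotations preserving a map of degree $m$, hence through a group of order dividing $m$. The same is true at nearby points. We say that this neighborhood has \emph{level} $k$.

Choose a finite cover of $\cQ'$ by these neighborhoods, with circles $\gamma_i$, and a subordinate piecewise linear partition of unity $\chi_i$. Let $J_0$ index the neighborhoods of the first kind and $J_1$ those of the second. We call $i$ \emph{active} at $\xi$ if $\chi_i(\xi)>0$. Let $U_k$ be the union of the neighborhoods of level $k$, and let $\rho_k$ be the sum of their functions $\chi_i$. By Lemma~\ref{lem:morava}(ii),
\begin{equation}\label{eq:euler}
\eu(\LL^{p^k})=0\quad\text{on }U_k.
\end{equation}

\medskip
\emph{Step 3: the space $\mathcal S$.}
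Choose a Hermitian metric on $\LL$, and put
\[
\mathcal S:=\{(\xi,(b_k)_k):\ \xi\in\cQ',\ b_k\in\LL_\xi^{p^k},\ |b_k|=\rho_k(\xi)\},
\]
where $b_k=0$ wherever $\rho_k=0$. Pullback to $\mathcal S$ is injective on cohomology relative to $\{\ev\in O\}$. To see this, adjoin the $b_k$ one at a time. At each stage, the mapping cone of the projection is the Thom space of $\LL^{p^k}$ relative to $\{\rho_k=0\}$. By the Thom isomorphism, a class in the kernel is a multiple of the Euler class on $U_k$. It vanishes by \eqref{eq:euler}.

At a point of $\mathcal S$, regard $b:=\sum_kb_k$ as a polynomial in the coordinate of $C_\xi$. Define a linear functional on $H^0(L^d(-\infty))$ by
\[
\Lambda(g):=\frac1{2\pi\sqrt{-1}}\left(
\sum_{i\in J_0}\chi_i\oint_{\gamma_i}\frac g{f_0^d}\frac{dt}t
+\sum_{i\in J_1}\chi_i\oint_{\gamma_i}b\,\frac g{f_0^d}\frac{dt}t\right).
\]
It depends continuously on the point of $\mathcal S$.

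\medskip
\emph{Step 4: $\Lambda$ does not vanish on $I_\xi$.}
Suppose that it does. Consider a component that carries an active circle and on which $f'$ has degree $m\geq1$. No $f_i$ vanishes identically on it. Let $P$ be the divisor of $f_0'$ on this component, and let $Q$ be the reduced divisor of its aligned points in $D$. Lemma~\ref{lem:phases} gives $\deg Q\leq4m$.

Let $g\in I_\xi$ range over the sections vanishing on all other components. Then $(g/f_0^d)\,dt/t$ ranges over all meromorphic one-forms with divisor at least $Q-dP$. In any coordinate whose point at infinity avoids $P$ and $Q$, these are the forms $QV\,dt/P^d$ of Lemma~\ref{lem:residues}. By the residue theorem, $\Lambda(g)$ is the sum in that lemma, with
\[
\omega_\tau=w_\tau^0+w_\tau^1b.
\]
Here $w_\tau^0$ and $w_\tau^1$ are the sums of $\chi_i(\xi)$ over the circles of $J_0$ and of $J_1$, respectively, that lie on this component and precede $\tau$.

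Suppose first that $b\neq0$. Use the component $C_\xi$ and its coordinate $t$. Let $m'$ be the number of zeros $\tau$ with $w^1_\tau>0$, counted with multiplicity. By \eqref{eq:second}, $1\leq\deg b\leq pm'$. Lemma~\ref{lem:residues} shows that $db/dt$ vanishes to order at least $dm_\tau-2$ at each of these zeros. Hence $\deg b>(d-2)m'>pm'$, a contradiction.

Suppose next that $b=0$, so that only indices in $J_0$ are active. Apply Lemma~\ref{lem:residues} with any linear polynomial in place of $b$. It shows that the constants $w_\tau^0$ agree on each component. Thus no active circle separates two zeros of $f_0'$ on its component.

Each active $\gamma_i$ therefore bounds a disc containing no such zero. This is also true when $f'$ is constant on its component. By the maximum principle, the disc maps into $B^+$. For $g\in I_\xi$, the normalized integral over $\gamma_i$ is the value of $g/f_0^d$ at the endpoint $y_i$ in this disc. By \eqref{eq:first}, $y_i$ is preceded by a component on which $f'$ is nonconstant. Also $y_i\neq y$, since $\xi\in\cQ'$.

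There is a $g\in I_\xi$ such that $g/f_0^d=1$ at every node that maps into $B^+$ and is preceded by a nonconstant component, and $g=0$ at all other endpoints. Indeed, where both prescribed values are zero, take $g=0$. On a constant component with prescribed values one there are no aligned points, and we take $g=f_0^d$. On any other component, we interpolate at the two endpoints and at no more than $4m$ aligned points. This section has $\Lambda(g)=1$, again a contradiction.

\medskip
\emph{Step 5: conclusion.}
By Step~4 and Lemma~\ref{lem:tests}, the subset $\{\operatorname{Re}\Lambda(g)>0\}$ of the pullback of $\cV$ to $\mathcal S$ has nonempty fibers. It is open and fiberwise convex in an affine bundle. A partition of unity and averaging over stabilizers give a continuous section.

This section has $g\neq0$, so it misses $Y$, and $\alpha$ pulls back to zero along it. The straight-line homotopy to $\sigma$ preserves $\ev$. Hence $\sigma^*\alpha$ vanishes in $\K^*(\mathcal S,\{\ev\in O\})$, and Step~3 completes the proof. \qed

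\section{Birational models and divisibility}\label{sec:birational}

We now prove Theorem~\ref{thm:B}. Let $\pi:W\to X$, $\beta$, $T$, and $p$ be as in its statement, and put $N=\dim X+2$. Since $X$ is uniruled, $d<N$, so \eqref{eq:range} holds.

\subsection{Contact conditions}
Choose a very ample divisor $H$ for which $\beta$ is minimal, and embed $W\subset\PP^r$ by $|H|$. Choose $a$ and an effective divisor $E$ with $\pi^*\cO(a)\simeq\cO(H+E)$. Multiplying the coordinates of $\PP^r$ by the equation of $E$ gives forms $G=(G_0,\ldots,G_r)$ of degree $a$ on $X$. They generate $\cO_W(-E)$ on $W$, and $W$ is the blowup of $X$ along the ideal $(G)$. Put
\[
e:=\pi^*\cO(1)\cdot\beta,\qquad\delta:=H\cdot\beta,\qquad
l:=E\cdot\beta=ae-\delta,\qquad\lambda:=(e,l).
\]
Fix $M>de$, and choose $h$ with $p^h>Ne+l$.

All rational curves of bounded degree through a general point are free \cite[Section~II.3]{Kollar96}. We may therefore choose a proper closed subset $Z\subset X$, containing $\{G=0\}$ and $\pi(T)$, with the following property:
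\begin{equation}\label{eq:minimal}
\begin{gathered}
\text{a nonconstant map $\PP^1\to W$ of $H$-degree at most $\delta$,}\\
\text{whose image is not contained in $\pi^{-1}(Z)$, has class $\beta$.}
\end{gathered}
\end{equation}
Take $x\in X\setminus Z$ general. For each nonzero type $\lambda'\leq\lambda$, define the \emph{contact locus}
\[
\cC_{\lambda'}:=\{g=0,\ G(Af)|_D=0\}\subset\cX_{\lambda'}.
\]

The walls lift to morphisms $\iota_\mu:\cX^\circ_{\lambda'-\mu}\times B\Gm\to\cX_{\lambda'}$ commuting with $\sigma$. For $\mu=(j,\kappa)$, we take on the new component the constant matrix $A(y)$ and the section $t^{dj}g(y)$. Then
\begin{equation}\label{eq:restriction}
\iota_\mu^{-1}(\cC_{\lambda'})\subset\cC_{\lambda'-\mu}\times B\Gm.
\end{equation}
Call a type $(j,\kappa)$ \emph{negative} if $\kappa>aj$.

\begin{proposition}\label{prop:negative}
Let $\lambda'\leq\lambda$ be negative. If $\alpha$ is an algebraic class on $\cX^\circ_{\lambda'}$ with support in $\cC_{\lambda'}$, then $\sigma^*\alpha=0$ on $\cQ_{\lambda'}$.
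\end{proposition}
\begin{proof}
We argue by induction on $|\lambda'|$. By Lemma~\ref{lem:extension}, extend $\alpha$ to an algebraic class on $\cX_{\lambda'}$ with support in $\cC_{\lambda'}$.

On $\cP_{\lambda'}$, the polynomial vector $G(f)$ is nonzero because $G(x)\neq0$. Its degree is less than $\deg D$, so $\sigma(\cP_{\lambda'})$ misses $\cC_{\lambda'}$. Thus $\sigma^*\alpha$ vanishes on $\cP_{\lambda'}$.

At a wall, at least one of $\lambda'-\mu$ and $\mu$ is negative. In the first case, \eqref{eq:restriction} and the induction hypothesis apply to the coefficients of $\iota_\mu^*\alpha$. In the second, the contact condition requires $t^{aj}G(A(y)f(y))$ to vanish to order $\kappa>aj$. This forces $\ev\in Z$, so Theorem~\ref{thm:vanishing} applies to the coefficients. In both cases $\iota_\mu^*\sigma^*\alpha=0$, and Lemma~\ref{lem:walls} finishes the proof.
\end{proof}

\subsection{The counting cycle}
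Let $\widehat T\subset\C^{r+1}$ be the affine cone over $T$. On $\cC_\lambda$, we can divide $G(Af)$ by a local equation of $D$ and evaluate the quotient at $y$. Let $\cC_T\subset\cC_\lambda$ be the closed substack where this value lies in $\widehat T$.

A map $\tilde f$ counted by $\nu(\beta,T)$ gives a point of $\cP_\lambda$, with $f=\pi\tilde f$ and $D=\tilde f^*E$. We call these points \emph{solutions}. They have trivial stabilizers, since minimality excludes multiple covers.

\begin{lemma}\label{lem:transverse}
At a solution, $\cC_T$ is smooth of codimension $\dim\cP_\lambda$ in $\cX_\lambda$ and is transverse to $\sigma$.
\end{lemma}
\begin{proof}
Near a solution, $f$ has no base points. Hence $\{g=0\}$ is smooth of codimension $de$, and it maps smoothly to the space of pairs $(D,\varphi)$, where $\varphi=[Af]$ is a morphism $D^+\to X$. The remaining conditions depend only on this pair.

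Consider an infinitesimal deformation of $(D,\varphi)$ satisfying these conditions. Since $X$ is smooth, we can extend $\varphi$ to a deformation of the formal germ of $f$ along $D^+$. The ideal $(G)$ then pulls back to the ideal of $D$, so the germ lifts to $W$. The lift pulls $E$ back to $D$ and sends $y$ into $T$. Conversely, every deformation of the germ of $\tilde f$ sending $y$ into $T$ gives such a pair. Since $W$ and $T$ are smooth, these deformations are unobstructed. Thus $\cC_T$ is smooth.

The cokernel of $\tilde f^*T_W\to f^*T_X$ has length $K_{W/X}\cdot\beta=K_W\cdot\beta+(N-d)e$. The lift determines $D$, which imposes $l$ further conditions. The codimension of $\cC_T$ is therefore at most
\[
de+\bigl(K_W\cdot\beta+(N-d)e\bigr)+l+(-K_W\cdot\beta-1)=Ne+l-1=\dim\cP_\lambda.
\]
By the universal property of the blowup, $\sigma^{-1}(\cC_T)$ is locally the scheme of maps defining $\nu(\beta,T)$, which is a reduced point. Equality and transversality follow.
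\end{proof}

Let $\Gamma$ be the union of the irreducible components of $\cC_T$ passing through the solutions, with its reduced structure. The next lemma controls the degenerations in $\Gamma$.

\begin{lemma}\label{lem:bubble}
Consider a point of $\Gamma$ whose cluster $\mu=(j,\kappa)$ satisfies $\mu\neq\lambda$ and $aj-\kappa\leq\delta$. Write $Af=t^j(v+O(t))$ at $y$. Then $[v]\in Z$.
\end{lemma}
\begin{proof}
Since $g=0$ and $M>dj$, we have $[v]\in X$. Suppose that $[v]\notin Z$, so that $G(v)\notin\widehat T$. If $j=0$, the contact condition gives $\kappa=0$, and the condition at $y$ then fails. Thus $j\geq1$.

The condition $f(y)\neq0$ holds generically on each component of $\Gamma$. Choose an arc $\operatorname{Spec}\C[[\varepsilon]]\to\Gamma$ through our point along which it holds generically. Choose a formal coordinate $t$ at $y$ and a trivialization of $L$. Near $y$, the divisor $D$ is defined by a monic polynomial $P\equiv t^\kappa\pmod\varepsilon$. Represent $Af$ by a polynomial vector $\varphi\in\C[[\varepsilon]][t]^N$. Then
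\[
\varphi(0)\neq0,\qquad t^M\mid F(\varphi),\qquad G(\varphi)=P\widehat G,\qquad\widehat G(0)\in\widehat T,
\]
and $\widehat G\equiv t^{aj-\kappa}(G(v)+O(t))\pmod\varepsilon$.

For rational $\rho>0$ and a polynomial vector $\Phi$, let $\inn_\rho\Phi$ be the coefficient of the lowest power of $\varepsilon$ in $\Phi(\varepsilon^\rho t)$. For small $\rho$, we have $\inn_\rho\varphi=t^jv$. For large $\rho$, it is the leading coefficient $v'$ of $\varphi(0)$. Since $G(\varphi(0))\in\widehat T$, we have $G(v')\in\widehat T$, and so $[v']\neq[v]$.

The vector $\inn_\rho\varphi$ is a monomial except at finitely many values of $\rho$. At such a value, its highest and lowest terms are the monomials for slightly smaller and slightly larger $\rho$. Let $\rho$ be the first value at which $\psi:=\inn_\rho\varphi$ defines a nonconstant map to $\PP$. Then $\deg\psi\leq j$, and this map sends $\infty$ to $[v]$.

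The order in $\varepsilon$ of $\varphi(\varepsilon^\rho t)$ is at most $j\rho$, while that of $F(\varphi)(\varepsilon^\rho t)$ is at least $M\rho>dj\rho$. Hence $F(\psi)=0$. Since $G(\psi)\neq0$, we also have
\[
G(\psi)=\inn_\rho P\cdot\inn_\rho\widehat G,\qquad\deg\inn_\rho\widehat G\leq aj-\kappa.
\]
Thus $\psi$ lifts to a nonconstant curve on $W$ of $H$-degree at most $aj-\kappa\leq\delta$. By \eqref{eq:minimal}, it has class $\beta$. This forces $j=e$ and $\kappa=l$, contrary to $\mu\neq\lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Let $\alpha\in\K^*_\Gamma(\cX_\lambda)$ be the class of an equivariant resolution of $\Gamma$ that is an isomorphism over its smooth locus. We compute $\sigma^*\alpha$ on $\cP_\lambda$ in two ways.

First, the only points of $\cP_\lambda$ in $\sigma^{-1}(\Gamma)$ are the solutions. Indeed, let $\xi$ be such a point. If $f'$ is nonconstant, its lift to $W$ has $H$-degree
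\[
ae-\deg\gcd G(f)\leq ae-l=\delta.
\]
By \eqref{eq:minimal} it has class $\beta$. Hence $f$ has no base points, $D$ is the divisor of $\gcd G(f)$, and $\xi$ is a solution. If $f'$ is constant, it equals $x$, and $D$ is at most $a$ times the base divisor. Away from $y$ this gives $l-\kappa\leq a(e-j)$, where $(j,\kappa)$ is the cluster. Thus $aj-\kappa\leq\delta$, and Lemma~\ref{lem:bubble} gives $x\in Z$, which is false. Lemma~\ref{lem:transverse} now yields
\begin{equation}\label{eq:count}
\sigma^*\alpha|_{\cP_\lambda}=\nu(\beta,T)\,[\mathrm{pt}].
\end{equation}

Second, Lemma~\ref{lem:bubble} with $\mu=0$ gives $\Gamma\cap\cX_\lambda^\circ\subset\{\ev\in Z\}$. By Theorem~\ref{thm:vanishing}, $\sigma^*\alpha$ vanishes on $\cQ_\lambda$. Consider a wall $\mu=(j,\kappa)$. If $\lambda-\mu$ is negative, then $\iota_\mu^*\sigma^*\alpha=0$ by \eqref{eq:restriction} and Proposition~\ref{prop:negative}. Otherwise $aj-\kappa\leq\delta$. Lemma~\ref{lem:bubble} then gives $\iota_\mu^{-1}(\Gamma)\subset\{\ev\in Z\}$, and $\iota_\mu^*\sigma^*\alpha=0$ by Theorem~\ref{thm:vanishing}.

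By Lemma~\ref{lem:walls}, the class \eqref{eq:count} is zero. Since $[\mathrm{pt}]\neq0$ by Lemma~\ref{lem:morava}(iii), the prime $p$ divides $\nu(\beta,T)$. \qed

\section{Fibrations on smooth hypersurfaces}\label{sec:fibrations}

We first turn Theorem~\ref{thm:B} into an inequality involving only the fibers of a fibration. We then evaluate it for quadrics and for bounded families of Fano varieties.

\subsection{Minimal curves on the fibers}
Let $Y\subset\PP^r$ be a uniruled variety, and let $y\in Y$ be very general. Let $\delta(Y)$ be the least degree of a rational curve through $y$, and let $c(Y)$ be the dimension of the union of the rational curves of this degree through $y$. Let $\nu(Y)$ be the number of these curves that meet a general linear subspace of codimension $c(Y)$. This number is positive. It is finite because, by bend-and-break \cite[Section~II.5]{Kollar96}, only finitely many of the curves pass through a second given point.

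\begin{proposition}\label{prop:fibers}
Let $X$ be a smooth hypersurface of degree $d$, and let $\varphi:X\dashrightarrow S$ be dominant, with irreducible general fiber. Suppose that $\psi:X\dashrightarrow\PP^r$ maps a very general fiber birationally onto a uniruled variety $Y$. Then
\[
\delta(Y)\,\nu(Y)\ \geq\prod_{\substack{3\leq p\leq d-14\\ p\ \mathrm{prime}}}p.
\]
\end{proposition}
\begin{proof}
We may assume that $S$ is projective. Let $\Pi\subset\PP^r$ be a general linear subspace of codimension $c(Y)$. Let $\psi_\Pi$ be the composite of $\psi$ with projection from $\Pi$, which is constant if $c(Y)=1$. Choose a smooth model $W\to X$ on which $\varphi,\psi,\psi_\Pi$ are morphisms. Let $H_1$ be the pullback of an ample divisor on $S$, and let $H_2,H_3$ be the pullbacks of hyperplanes under $\psi,\psi_\Pi$.

Among the classes of free curves on $W$, minimize the degrees against $H_1,H_2,H_3$ lexicographically. Then choose an ample divisor $H_4$ whose degree is minimized on exactly one of the remaining classes, say $\beta$. The class $\beta$ is minimal for $a_1H_1+a_2H_2+a_3H_3+H_4$ when $a_1\gg a_2\gg a_3\gg0$.

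Every rational curve through a very general point of $W$ is free. Hence the curves of class $\beta$ through this point lie in its fiber and map birationally onto curves of degree $\delta(Y)$. Their images meet $\Pi$. This is automatic if $c(Y)=1$, and otherwise it is equivalent to $H_3\cdot\beta<\delta(Y)$, which holds by the choice of $\beta$. Their number $\nu'$ therefore satisfies $1\leq\nu'\leq\nu(Y)$.

These curves are free and finite in number, so $-K_W\cdot\beta=2$. Let $T$ be the preimage under $\psi$ of a general hyperplane. Then $\nu(\beta,T)=\delta(Y)\nu'$ is positive, and by Theorem~\ref{thm:B} it is divisible by the displayed product.
\end{proof}

\subsection{Quadric bundles and fibers of bounded dimension}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
A quadric bundle structure gives maps $\varphi,\psi$ for which $Y$ is an irreducible quadric. If $Y$ is a conic, then $\delta(Y)=2$ and $\nu(Y)=1$. Otherwise $\delta(Y)=1$, and the lines through $y$ sweep out the tangent hyperplane section at $y$, so $\nu(Y)\leq2$. In both cases $\delta(Y)\nu(Y)\leq2$. For $d\geq17$, the product in Proposition~\ref{prop:fibers} is at least three.
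\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Suppose that $X$ has such a fibration. Run a relative minimal model program on a smooth model. By \cite[Corollary~1.3.3]{BCHM}, $X$ is birational to a Mori fiber space whose general fiber $Y$ is a terminal Fano variety with $1\leq\dim Y\leq k$.

These varieties form a bounded family \cite[Theorem~1.1]{Birkar}. Thus there is an integer $s$, depending only on $k$, for which $-sK_Y$ is very ample of bounded degree. The system $|-sK|$ on the generic fiber defines a map $\psi$ as in Proposition~\ref{prop:fibers}. A general point of $Y$ lies on a rational curve of anticanonical degree at most $2k$ \cite{MM}, so $\delta(Y)\leq2ks$.

Consider the rational curves of bounded degree on such a $Y$ that pass through a given point and meet a given linear subspace. They are parametrized by the fibers of a single morphism of finite type, and the finite fibers of such a morphism have bounded cardinality. Hence $\delta(Y)\nu(Y)$ is bounded in terms of $k$. Proposition~\ref{prop:fibers} then bounds $d$ in terms of $k$ alone.
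\end{proof}

\begin{thebibliography}{99}

\bibitem{ABl} M.~Abouzaid and A.~J.~Blumberg, \emph{Arnold conjecture and Morava $K$-theory}, arXiv:2103.01507.

\bibitem{AMS} M.~Abouzaid, M.~McLean, and I.~Smith, \emph{Gromov--Witten invariants in complex and Morava-local $K$-theories}, arXiv:2307.01883.

\bibitem{AB} M.~F.~Atiyah and R.~Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A \textbf{308} (1983), 523--615.

\bibitem{Birkar} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021), 347--405.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem{BBPZ} C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka, and Z.~Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

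\bibitem{CKPZ} L.~F.~Cavenaghi, L.~Katzarkov, D.~Pomerleano, and Z.~Zhang, \emph{An atomic approach to Shokurov's conic-bundle conjecture}, arXiv:2610.41174.

\bibitem{CFK} I.~Ciocan-Fontanine and B.~Kim, \emph{Big $I$-functions}, arXiv:1401.7417.

\bibitem{CKM} I.~Ciocan-Fontanine, B.~Kim, and D.~Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. \textbf{75} (2014), 17--47.

\bibitem{deFernex} T.~de Fernex, \emph{Birationally rigid hypersurfaces}, Invent. Math. \textbf{192} (2013), 533--566; erratum, \textbf{203} (2016), 675--680.

\bibitem{Fiammengo} E.~Fiammengo, \emph{Hypersurfaces that are far from ruled}, arXiv:2611.22972.

\bibitem{Givental} A.~Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996), 613--663.

\bibitem{Hotchkiss} J.~Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

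\bibitem{HLR} J.~Hu, T.-J.~Li, and Y.~Ruan, \emph{Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. \textbf{172} (2008), 231--275.

\bibitem{IM} V.~A.~Iskovskikh and Yu.~I.~Manin, \emph{Three-dimensional quartics and counterexamples to the L\"uroth problem}, Mat. Sb. \textbf{86} (1971), 140--166.

\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, and T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem{Kollar95} J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem{Kollar96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Levine} M.~Levine, \emph{Comparison of cobordism theories}, J. Algebra \textbf{322} (2009), 3291--3317.

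\bibitem{LM} M.~Levine and F.~Morel, \emph{Algebraic cobordism}, Springer, 2007.

\bibitem{MM} Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. \textbf{124} (1986), 65--69.

\bibitem{Pukhlikov} A.~V.~Pukhlikov, \emph{Birational geometry of Fano hypersurfaces of index two}, arXiv:1310.2572.

\bibitem{Ravenel} D.~C.~Ravenel, \emph{Morava $K$-theories and finite groups}, Contemp. Math. \textbf{12} (1982), 289--292.

\bibitem{Zhou} Y.~Zhou, \emph{Quasimap wall-crossing for GIT quotients}, arXiv:1911.02745.

\end{thebibliography}
\end{document}
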